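\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pure}{\mathrm{pure}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\UCom}{\mathrm{UCom}}
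\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\laxlim}{laxlim}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\begin{document}
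\title{Rational ultracommutative rings for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algebraic model for rational global ultracommutative rings in which all compact Lie groups take part. The geometric fixed points of such a ring are related by geometric norms along subgroups of finite index, and by Laurent expansions along homomorphisms with large image. We prove that there is no further structure: rational ultracommutative rings are equivalent to commutative differential graded algebras in an explicit abelian category recording these two kinds of operations. On finite groups the model reduces to that of Balderrama--Davies--Linskens.

The proof has two main steps. Near any given subgroup the norm functors are rationally linear, so ultracommutative rings are $\mathbf{E}_\infty$ algebras in a stable category. That category has an automorphism which acts by weights and forces it to be algebraic. As an application, we construct a rational ultracommutative elliptic cohomology theory for all compact Lie groups whose norms come from isogenies.
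\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Global homotopy theory} treats all compact Lie groups of equivariance at once \cite{Sch}, and its highly structured commutative rings are the \emph{ultracommutative} ones. Such a ring $R$ has geometric fixed points $\Phi^GR$ for every $G$. These are linked by inflations along surjections and by \emph{geometric norms} $\Phi^HR\to\Phi^GR$ along subgroups of finite index. Balderrama, Davies and Linskens \cite{BDL} proved that, rationally and as long as only finite groups are considered, an ultracommutative ring is the same thing as a diagram of this shape.

This description breaks down for groups of positive dimension, because the geometric fixed points are no longer independent of one another. For rational $K$-theory, $\pi_0\Phi^{U(1)}$ consists of rational functions on the multiplicative group with poles at roots of unity, while $\pi_0\Phi^{C_n}=\Q(\zeta_n)$. The two are related by Laurent expansion at $\zeta_n$, which is neither an inflation nor a norm. A second phenomenon occurs for $O(2)$, which is a limit of dihedral groups: a class in $\pi_*\Phi^{O(2)}R$ has a value at all but finitely many of them. The norm from $U(1)$ to $O(2)$ ties the two phenomena together. Our aim is to describe this structure for all compact Lie groups and to prove that it is complete.

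Call a homomorphism $\alpha\colon K\to G$ \emph{large} if its image and the connected centre of $G_0$ generate $G$. Let $\z_G$ be the rational Lie algebra of the centre of $G$. A \emph{Laurent system} $M$ consists of graded $\Q$-vector spaces $M(G)$ and two kinds of operations:
\begin{align*}
H\subset G\text{ of finite index}\quad&\leadsto\quad N_H^G\colon M(H)\to M(G),\\
\alpha\colon K\to G\text{ large}\quad&\leadsto\quad m\mapsto m_\alpha(z)\in M(K)(\!(\z_G)\!).
\end{align*}
For a given $m\in M(G)$, the Laurent series $m_\alpha(z)$ is defined for ``almost all'' $\alpha$, and its poles are bounded by the Euler classes of a single representation. Norms are transitive and commute with expansions, and expansions satisfy
\[
(m_\alpha(z))_\beta(w)=m_{\alpha\beta}(\alpha_*w+z).
\]
The precise definition is Definition~\ref{def:laurent}. Laurent systems form an abelian category $\cA$, with tensor product formed groupwise.

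\begin{theoremalph}\label{thm:A}
The category $\UCom_\Q$ of rational ultracommutative rings for all compact Lie groups is equivalent to the category obtained from commutative differential graded algebras in $\cA$ by inverting the quasi-isomorphisms. If $R$ corresponds to $A$, then $\Phi^GR\simeq A(G)$ for every $G$, and the norms of $A$ induce the geometric norms on $\pi_*\Phi^\bullet R$.
\end{theoremalph}

Between finite groups the large homomorphisms are the surjections and $\z_G=0$, so expansions are just inflations. The finite part of a Laurent system is therefore the diagram that appears in \cite{BDL}.

We define ultracommutative rings as \cite{BDL} does, by a partially lax limit of the categories of $G$-spectra with their norms (Definition~\ref{def:ucom}). This agrees with Schwede's point-set notion for finite groups \cite{LLP}, and on underlying global spectra for all compact Lie groups \cite{LNP}. We do not prove the point-set comparison for norms between groups of positive dimension.

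Theorem~\ref{thm:A} belongs to Greenlees' programme of algebraic models. For a fixed group of positive dimension, models of rational $G$-spectra have been built for the circle \cite{Gr99}, for tori \cite{GS}, for $O(2)$ \cite{Bar}, and for further groups of small rank; see \cite{BBG} for a general framework and \cite{Gr26} for recent work. Our expansions are modelled on the structure maps in those categories. Models for commutative rings \emph{without} norms are known for the circle \cite{BGK}. The earlier models \emph{with} norms that we know of are all for finite groups \cite{Wim,BDL}.

Here is an outline of the proof. In \S\ref{sec:G} we show that rational $G$-spectra are comonadic over their geometric fixed points, and that the comonad at $G$ sees only large subgroups. A large subgroup acts transitively on every finite orbit, so on large subgroups the norm functors are exact. In \S\ref{sec:linear} we combine this with the Kan extension method of \cite{BDL} to write $\UCom_\Q\simeq\CAlg(\cM)$ for a \emph{stable} category $\cM$. We then show that homotopy groups in $\cM$ are Laurent systems. The centralizers which enter into $\cM$ have tori as identity components. In \S\ref{sec:weights} we use discrete approximations of these, in the sense of Dwyer--Wilkerson \cite{DW}, to construct an automorphism of $\cM$ which scales every torus. That such an automorphism forces formality is an idea of Sullivan \cite{Sul}; see \cite{CH} for a categorical version. We finish the proof in \S\ref{sec:main} and treat elliptic cohomology in \S\ref{sec:elliptic}.

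\subsection*{Notation and conventions}
Groups are compact Lie groups, subgroups are closed, and representations are unitary and finite-dimensional. ``Category'' means $\infty$-category, and homology is rational.
\begin{itemize}
\item $G_0$ is the identity component of $G$, and $G'=[G_0,G_0]$. The identity component of the centre of $G$ is $Z_G$, and $\z_G=H_2(BZ_G)$ is placed in degree $2$. The Weyl group of $K\subset G$ is $W_GK$.
\item $\cG$ is the global orbit category. Its objects are written $BG$, and $\Map(BK,BG)=|\Hom(K,G)/\!/G|\simeq\coprod_{[\alpha]}BC_\alpha$, where $C_\alpha$ is the centralizer of the image of $\alpha$.
\item $\cE$, $\cO$, $\cN$, $\cL$ are the wide subcategories of $\cG$ given by the surjections, the injections, the injections of finite index, and the large homomorphisms. Their finite coproduct completions are $\bE,\bO,\bN,\bL\subset\bG$. The pair $(\cE,\cO)$ is a factorization system, and $\cO_G=\cO_{/BG}$ is the orbit category of $G$ \cite[\S6]{LNP}.
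\item $\Span(\cC,L,R)$ is the category of spans with backwards legs in $L$ and forwards legs in $R$. For a diagram of categories indexed by a marked category, $\laxlim^\dagger$ is the category of sections of its cocartesian unstraightening which are cocartesian over the marked maps.
\item $\D$ is the derived category of $\Q$, and $a_V\colon S^0\to S^V$ is the Euler class of $V$.
\end{itemize}

\section{Review of global homotopy theory for compact Lie groups}

We start with the group theory.

\begin{mydef}
A homomorphism $\alpha\colon K\to G$ is \emph{large} if $\alpha(K)T=G$, where $T=Z_{G_0}$. A subgroup is large if its inclusion is.
\end{mydef}

\begin{lemma}\label{lem:large}
\leavevmode
\begin{enumerate}
\item A homomorphism is large if and only if its image contains $G'$ and meets every component of $G$. Large homomorphisms are closed under composition, and a proper large subgroup of $G$ has smaller dimension than $G$.
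\item If $\alpha\colon K\to G$ is large, then $(C_\alpha)_0=Z_G$. In particular $\alpha$ induces a map $\alpha_*\colon\z_K\to\z_G$.
\item Let $\alpha$ be large, let $H\subset G$ have finite index, and put $K_H=\alpha^{-1}H$. Then $\alpha(K)H=G$, the restriction $\alpha_H\colon K_H\to H$ is large, and $\z_G\subset\z_H$.
\item There is an idempotent $e_G\in\pi_0^G(\mathbf{S}_\Q)$ whose degree on $K$-fixed points is $1$ if $K$ is large and $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $G_0=G'T$. If $\alpha(K)T=G$, then $\alpha(K_0)T=G_0$, and taking commutators gives $\alpha(K')=G'$. This proves (1), and (3) follows because $H_0=G_0$. The group $(C_\alpha)_0$ centralizes $G'$, so it lies in $T$. It therefore commutes with $\alpha(K)T=G$, which proves (2).

The identity component of $G/T$ is semisimple. Hence $G/T$ is not a limit of proper subgroups and has no nontrivial torus quotient. The rational Burnside ring is the ring of continuous functions on the space of conjugacy classes of subgroups with finite Weyl group; for these facts see \cite[Ch.IV]{tD}. So the rational Burnside ring of $G/T$ contains an idempotent of degree $1$ at $G/T$ and degree $0$ at every proper subgroup. Its inflation is $e_G$.
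\end{proof}

If $H\subset G$ has finite index, then $\Map(BK,BH)\to\Map(BK,BG)$ is a covering with fibre $(G/H)^\alpha$ over $\alpha$. Thus maps in $\bN$ admit pullbacks in $\bG$, given by the double coset formula.

For $X\in\bG$, let $\bO_X=\bO_{/X}$. Taking images makes $\bO_X$ covariant in $X$. Along a map in $\bN$ the resulting functor has a right adjoint given by pullback, and images commute with these pullbacks. Unfurling \cite[Ex.3.4]{HHLN} therefore gives a functor
\[
\bO_\bullet\colon\Span(\bG,\bG,\bN)^\op\to\Cat.
\]
Precomposition then makes the categories $\cS_X=\Fun^\times(\bO_X^\op,\cS)$ of $X$-spaces into a functor on $\Span(\bG,\bG,\bN)$.

\begin{prop}
The categories of equivariant spectra extend to a product-preserving functor $\Sp_\bullet\colon\Span(\bG,\bG,\bN)\to\Cat$, equipped with a natural transformation $\Sigma^\infty_+\colon\cS_\bullet\Rightarrow\Sp_\bullet$. Backwards maps act by restriction. Forwards maps act by norms $N_H^G$, which preserve sifted colimits and extend the indexed smash product of pointed spaces. There are natural equivalences
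\begin{equation}\label{eq:phinorm}
\Phi^J\alpha^*X\simeq\Phi^{\alpha(J)}X,\qquad\Phi^KN_H^GX\simeq\bigotimes_{g\in K\backslash G/H}\Phi^{K^g\cap H}X.
\end{equation}
\end{prop}
\begin{proof}
We follow Bachmann--Hoyois \cite[\S\S3, 4, 6.1, 9]{BH}. Choose a regular cardinal $\kappa$ for which the $\kappa$-compact objects $\cK_X\subset\cS_X$ form a subfunctor. The transition functors preserve limits and summand inclusions. They therefore act on the categories $\cK_{X+}$ of objects with a disjoint base point, and by left Kan extension on $\mathcal P_\Sigma(\cK_{X+})\simeq\mathcal P_\Sigma(\cK_X)_*$. The value of a transition functor on an orbit is a smash product of values on orbits: this holds on $\cK_{X+}$, and both sides preserve sifted colimits. Hence the transition functors descend to the localizations $\cS_{X*}$, where they preserve sifted colimits and representation spheres.

The category $\Sp_X$ is obtained from $\cS_{X*}$ by inverting representation spheres \cite[Cor.C.7]{GM}. By \cite[Lm.4.1]{BH}, this inversion is also universal among symmetric monoidal functors that preserve sifted colimits. So the diagram extends to $\Sp_\bullet$. The same universal property reduces \eqref{eq:phinorm} to the case of pointed spaces, where it is clear.
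\end{proof}

\begin{mydef}\label{def:ucom}
The category of \emph{ultracommutative rings} is the partially lax limit
\[
\UCom=\underset{(\Span(\bG,\bG,\bN),\,\bO^\op)}{\laxlim^\dagger}\Sp_\bullet.
\]
The full subcategory $\UCom_\Q$ consists of those $R$ for which every $R_G$ is rational.
\end{mydef}

If the transition functors of a diagram preserve the equivalences of a family of localizations, then the localized categories again form a diagram. By \eqref{eq:phinorm}, this applies to rationalization. As restrictions preserve rational objects, $\UCom_\Q$ is the partially lax limit of the rationalized diagram. \emph{From now on $\Sp_G$ denotes the category of rational $G$-spectra.}

We will use two formal results from \cite{BDL}.

\begin{prop}[{\cite[Pr.4.3, Lm.4.5]{BDL}}]\label{prop:bdl}
\leavevmode
\begin{enumerate}
\item Let $(L,R)$ be a factorization system on $\cC$. Let $\iota\colon\cD\subset\cC$ be a subcategory containing $R$ on which $(\cD\cap L,R)$ is a factorization system. Then for every $F\colon\cD\to\Cat$ the right Kan extension satisfies $\laxlim^\dagger_{(\cC,L)}\iota_*F\simeq\laxlim^\dagger_{(\cD,\cD\cap L)}F$.
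\item Let $L,R\subset\cC$ be wide subcategories closed under pullback along each other. The span category of their finite coproduct completions is the cocartesian operad on $\Span(\cC,L,R)$, and its inert maps are the backwards fold maps.
\end{enumerate}
\end{prop}

By Lemma~\ref{lem:large}(3), the following categories are defined:
\[
\cJ_0=\Span(\cG,\cE,\cN)\subset\cJ=\Span(\cG,\cL,\cN).
\]

\section{Laurent systems}

This section is purely algebraic. For a graded vector space $U$, let $U[\![\z_G]\!]=\Hom(\Sym\z_G,U)$ be the graded space of $U$-valued power series $f(z)$ in a variable $z\in\z_G$. It is a torsion-free module over $\Sym\z_G^*$. We write $U(\!(\z_G)\!)$ for its localization at the nonzero linear forms.

\begin{mydef}
A \emph{denominator} for $G$ is a representation $V$ with $V^G=0$. Given a large $\alpha\colon K\to G$, let $V^\alpha$ be the fixed space of $\alpha(K)$, and let $e_V(\alpha)\in\Sym\z_G^*$ be the product of the weights of $Z_G$ on $V^\alpha$. We call $\alpha$ \emph{$V$-regular} if $e_V(\alpha)\neq0$. A statement holds for \emph{almost all} $\alpha$ if, for some denominator $V$, it holds for all $V$-regular $\alpha$.
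\end{mydef}

Since $e_{V\oplus W}=e_Ve_W$, finitely many such statements may be combined. A surjection has $e_V(\alpha)=1$ for all $V$, so it is never excluded.

\begin{mydef}
Suppose given a graded vector space $M(K)$ for every group $K$. A \emph{germ} on $G$ is a homogeneous family $f_\alpha\in M(K)(\!(\z_G)\!)$, defined for almost all $\alpha\colon K\to G$ and depending only on the conjugacy class of $\alpha$. We require that, for some denominator $V$, the series $e_V(\alpha)f_\alpha$ is a power series for almost all $\alpha$. Two germs are equal if they agree for almost all $\alpha$.
\end{mydef}

\begin{example}
For $G=U(1)$, every $\alpha$ is large and regular. A germ is a family of Laurent series in one variable, with poles of bounded order which occur for only finitely many images $\alpha(K)$. For $G=O(2)$ we have $\z_G=0$, and $\alpha$ is large when its image contains a reflection. Here ``almost all'' allows us to exclude finitely many conjugacy classes of finite images.
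\end{example}

Two identities between Euler classes will give meaning to the axioms. Let $\alpha\colon K\to G$ and $\beta\colon J\to K$ be large, and write $\alpha^*V=V^\alpha\oplus V'$. Then $V'$ is a denominator for $K$, and for $w\in\z_K$ and $z\in\z_G$ we have
\begin{equation}\label{eq:euler1}
e_V(\alpha\beta)(\alpha_*w+z)=e_V(\alpha)(z)\,e'(w,z),\qquad e'(w,0)=e_{V'}(\beta)(w).
\end{equation}
Here $e'$ is the product of the weights of $Z_K\times Z_G$ on $(V')^\beta$. Thus, if $\alpha$ is $V$-regular and $\beta$ is $V'$-regular, then $\alpha\beta$ is $V$-regular and $e'$ is invertible in $\Q(\!(\z_K)\!)[\![\z_G]\!]$. Next, if $H\subset G$ has finite index and $V$ is a denominator for $H$, then $\Ind_H^GV$ is a denominator for $G$. As $\alpha(K)H=G$, we have $(\Ind V)^\alpha=V^{\alpha_H}$, and so
\begin{equation}\label{eq:euler2}
e_{\Ind V}(\alpha)=e_V(\alpha_H)|_{\z_G}.
\end{equation}

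\begin{mydef}\label{def:laurent}
A \emph{Laurent system} $M$ consists of a graded vector space $M(G)$ for every group $G$, a linear map $m\mapsto(m_\alpha)$ from $M(G)$ to germs on $G$, and a linear map $N_H^G\colon M(H)\to M(G)$ for every subgroup of finite index. These maps have degree zero and satisfy the following axioms.
\begin{itemize}
\item[(L1)] $m_{\id}(0)=m$.
\item[(L2)] $(m_\alpha(z))_\beta(w)=m_{\alpha\beta}(\alpha_*w+z)$, in the following sense. Each $m$ has a denominator $V$ such that $g_\alpha=e_V(\alpha)m_\alpha$ is a power series for all $V$-regular $\alpha$, and such that for each of these $\alpha$ and each $r\geq0$ we have
\[
e'(w,z)\cdot(g_\alpha(z))_\beta(w)\equiv g_{\alpha\beta}(\alpha_*w+z)\pmod{z^r}
\]
for almost all $\beta$. On the left, $(-)_\beta$ is applied to each coefficient of $g_\alpha$.
\item[(L3)] $N_G^G=\id$ and $N_H^GN_J^H=N_J^G$.
\item[(L4)] For each $m\in M(H)$ we have $(N_H^Gm)_\alpha=N_{K_H}^K(m_{\alpha_H})|_{\z_G}$ for almost all $\alpha$. The restriction makes sense by \eqref{eq:euler2}.
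\end{itemize}
We write $\cA$ for the category of Laurent systems and degree zero maps commuting with this structure. A \emph{Taylor system} is defined in the same way using only surjective $\alpha$ and $\beta$, so that all expansions are power series. We write $\cT$ for their category and $U\colon\cA\to\cT$ for the forgetful functor. The superscript $\ev$ denotes the systems concentrated in even degrees.
\end{mydef}

Both categories are symmetric monoidal, with $(M\otimes M')(G)=M(G)\otimes M'(G)$, with $(m\otimes m')_\alpha=m_\alpha\otimes m'_\alpha$, and with norms acting diagonally. A commutative differential graded algebra in $\cA$ is therefore a family of ordinary ones $A(G)$, whose norms and expansions are unital, multiplicative, and commute with the differentials.

\begin{lemma}\label{lem:abelian}
The categories $\cA$ and $\cT$ are Grothendieck abelian. Their kernels and colimits are formed groupwise, and their tensor products are exact. Moreover, $\cT$ is the category of graded linear functors from the homology category $H_*\cJ_0$ to graded vector spaces.
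\end{lemma}
\begin{proof}
The space of germs on $G$ is a filtered colimit, over $V$, of products of shifts of the spaces $M(K)[\![\z_G]\!]$. It is therefore exact in $M$, and so kernels and cokernels inherit expansions. Filtered colimits inherit them from representatives. There are only countably many groups and conjugacy classes of homomorphisms, up to isomorphism. So every element lies in a subsystem with countable-dimensional values, and these subsystems generate.

The space $H_*\Map_\cE(BK,BG)$ is a sum of copies of $\Sym\z_G$ indexed by conjugacy classes of surjections, and composition is induced by $(w,z)\mapsto\alpha_*w+z$. A functor on $H_*\cE^\op$ is thus a family of power series satisfying (L1) and (L2). Next,
\[
H_*\Map_{\cJ_0}(BQ,BG)=\bigoplus_{(H)}H_*\Map_\cE(BH,BQ)_{W_GH},
\]
where the sum is over conjugacy classes of subgroups of finite index. Given a Taylor system, let the $H$th summand act by expansion followed by $N_H^G$. This factors through the coinvariants by (L4) for inner automorphisms. Composition of spans is determined by composition of the two legs and by base change, and these correspond to (L2), (L3) and (L4). The construction is visibly reversible.
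\end{proof}

\section{Geometric fixed points of equivariant spectra}\label{sec:G}

Let $\cB_G=\Fun(\cO_G^\simeq,\D)$. Geometric fixed points with their Weyl group actions define a conservative symmetric monoidal functor $\Phi\colon\Sp_G\to\cB_G$ which preserves colimits. We write $\Phi_*$ for its right adjoint. The idempotent $e_G$ splits off factors
\[
\Sp_G^\sharp=e_G\Sp_G,\qquad\cB_G^\sharp=e_G\cB_G=\Fun((\cO_G^\sharp)^\simeq,\D),
\]
where $\cO_G^\sharp\subset\cO_G$ is the full subcategory on the large subgroups.

\begin{lemma}\label{lem:cofree}
The functor $\Phi_*$ commutes with $e_G$ and with restriction to subgroups. For $Y\in\cB_G$ we have
\begin{equation}\label{eq:comonad}
\Phi^G\Phi_*Y\simeq\colim_{V^G=0}\ \prod_{(K)\text{ large}}\bigl(S^{V^K}\otimes Y(K)\bigr)^{hW_GK}.
\end{equation}
\end{lemma}
\begin{proof}
Being symmetric monoidal, $\Phi$ respects the product decompositions defined by $e_G$, and hence so does $\Phi_*$. On left adjoints, the claim about restriction to $H\subset G$ says that $\Phi$ takes induction to left Kan extension along $\cO_H^\simeq\to\cO_G^\simeq$. It suffices to check this on orbits $H/J$. There it says that $(G/J)^K$ is the colimit of the fibres of $(G/J)^K\to(G/H)^K$, which is true.

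For \eqref{eq:comonad} we may now replace $Y$ by $e_GY$. The formula then follows from $\Phi^GX=\colim_V(S^V\otimes X)^G$ and $(S^V\otimes\Phi_*Y)^G=\map(\Phi S^{-V},Y)$.
\end{proof}

\begin{prop}\label{prop:comonadic}
Let $F$ be the fibre of the unit $\id\to\Phi_*\Phi$. Then $\Phi^KF^kX=0$ whenever $\dim K<k$. The functors $\Phi\colon\Sp_G\to\cB_G$ and $\Phi\colon\Sp_G^\sharp\to\cB_G^\sharp$ are comonadic.
\end{prop}
\begin{proof}
Let $\bar L$ be the fibre of the counit $\Phi\Phi_*\to\id$. The triangle identity gives $\Phi F\simeq\Sigma^{-1}\bar L\Phi$. By Lemma~\ref{lem:cofree}, we have $(\bar LY)(K)=0$ as soon as $Y$ vanishes on the proper large subgroups of $K$. Those subgroups have smaller dimension than $K$, so the first claim follows by induction on $k$.

In particular $F^{\dim G+1}=0$. The identity functor thus has a finite filtration with layers $\Phi_*\Sigma^{-k}\bar L^k\Phi$. Each layer takes a $\Phi$-split cosimplicial object to a split one. Hence $\Phi$ preserves totalizations of $\Phi$-split objects, and the Barr--Beck--Lurie theorem applies. The second functor is a direct factor of the first.
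\end{proof}

Comonadicity passes to partially lax limits.

\begin{lemma}\label{lem:laxlim}
Let $\Phi\colon\cC_\bullet\Rightarrow\cC'_\bullet$ be a natural transformation between diagrams of complete categories indexed by a marked category. Suppose that each component of $\Phi$ is comonadic. Suppose also that the marked transition functors preserve limits and commute with the right adjoints $\Phi_*$. Then $\laxlim^\dagger\Phi$ is comonadic, and its right adjoint is computed pointwise.
\end{lemma}
\begin{proof}
The functors $\Phi_*$ assemble into a relative right adjoint on unstraightenings \cite[\S7.3.2]{HA}. This gives a right adjoint on sections, which preserves the partially lax limits by hypothesis. Limits of sections are computed pointwise, and the same holds in the partially lax limits because marked transition functors preserve limits. The conditions of the Barr--Beck--Lurie theorem can therefore be checked pointwise.
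\end{proof}

We will repeatedly use the following consequence of that theorem \cite[Cor.4.7.3.16]{HA}: a functor between two categories comonadic over the same base is an equivalence if it commutes with the right adjoints.

\section{Geometric fixed points of ultracommutative rings}\label{sec:linear}

If $K\subset G$ is large, then the tensor product in \eqref{eq:phinorm} has a single factor:
\[
\Phi^KN_H^GX\simeq\Phi^{K\cap H}X.
\]
Consequently, norms and restrictions along large homomorphisms descend to the localizations $\Sp_G^\sharp$, and there they preserve \emph{all} colimits. We obtain a diagram $\Sp_\bullet^\sharp$ on $\cJ$ of stable presentably symmetric monoidal categories.

\begin{mydef}
Mark the backwards large injections in $\cJ$, and put
\[
\cM=\laxlim^\dagger_{\cJ}\Sp_\bullet^\sharp,\qquad\cB=\Fun(\cJ_0,\D).
\]
Both are stable and presentably symmetric monoidal, with limits, colimits and tensor products computed pointwise.
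\end{mydef}

The localizations $\Phi^G\colon\Sp_G^\sharp\to\D$ are compatible with the transition functors of $\cJ_0$. The localized diagram is constant, as $\D$ is initial among rational stable presentably symmetric monoidal categories. This defines a symmetric monoidal functor $\Phi\colon\cM\to\cB$.

\begin{theorem}\label{thm:linear}
The functor $\Phi\colon\cM\to\cB$ is comonadic. Its right adjoint satisfies $(\Phi_*Y)_G=\Phi_*(Y_G)$, where $Y_G\in\cB_G^\sharp$ is given by $K\mapsto Y(BK)$. Moreover, there is an equivalence
\[
\UCom_\Q\simeq\CAlg(\cM),\qquad R\mapsto(e_GR_G)_G.
\]
\end{theorem}
\begin{proof}
The backwards large injections and the maps in $\cJ_0$ form a factorization system on $\cJ$. Write $\iota\colon\cJ_0\subset\cJ$. In the pointwise formula for $(\iota_*\D)(BG)$ we may restrict to the groupoid of backwards large injections out of $BG$, and so $(\iota_*\D)(BG)=\cB_G^\sharp$. By Proposition~\ref{prop:bdl}(1), we have $\laxlim^\dagger\iota_*\D\simeq\cB$. The transformation $\Sp^\sharp_\bullet\Rightarrow\iota_*\D$ adjoint to geometric fixed points has the functors $\Phi\colon\Sp_G^\sharp\to\cB_G^\sharp$ as its components. The first two claims now follow from Lemma~\ref{lem:cofree}, Proposition~\ref{prop:comonadic} and Lemma~\ref{lem:laxlim}. It follows that $\CAlg(\cM)\to\CAlg(\cB)$ is comonadic as well.

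Next apply the same argument to the inclusion
\[
\Span(\bG,\bE,\bN)\subset\Span(\bG,\bG,\bN)
\]
and the diagram $X\mapsto\D^{\pi_0X}$ on its source, in which forwards maps act by tensor products. The right Kan extension has value $\cB_G$ at $BG$, and its partially lax limit is $\CAlg(\cB)$. These are \cite[Pr.3.2, Pr.4.6]{BDL}; their proofs use only the factorization system and pullbacks along $\bN$, and so apply unchanged. We conclude that $\UCom_\Q\to\CAlg(\cB)$ is comonadic, and that its right adjoint is given at $BG$ by $\Phi_*\colon\cB_G\to\Sp_G$.

Finally, restrict an ultracommutative ring to $\Span(\bG,\bL,\bN)$ and apply the idempotents $e_G$. This span category is the cocartesian operad on $\cJ$ by Proposition~\ref{prop:bdl}(2), so the result is a commutative algebra in $\cM$ \cite[\S5]{LNP}. We have defined a functor $\UCom_\Q\to\CAlg(\cM)$ over $\CAlg(\cB)$. It commutes with the right adjoints because $\Phi_*$ commutes with $e_G$. It is therefore an equivalence.
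\end{proof}

For $X\in\cM$, write $hX(G)=\pi_*\Phi^GX$. By Lemma~\ref{lem:abelian}, this is a Taylor system. We now extend it to a Laurent system.

\begin{construction}
Represent $m\in hX(G)$ by a class $\tilde m\in\pi_*^G(S^V\otimes X_G)$, for some denominator $V$. Given a large $\alpha\colon K\to G$, consider the family of maps $BK\to BG$ parametrized by $BZ_G\to BC_\alpha$. Pull $\tilde m$ back along this family, apply the structure map $\alpha^*X_G\to X_K$, and take $\Phi^K$. The result is a section over $BZ_G$ of $S^{V^\alpha}\otimes\Phi^KX$, where $\Phi^KX$ is constant. By the Thom isomorphism, this is a power series $\tilde m_\alpha\in hX(K)[\![\z_G]\!]$. For $V$-regular $\alpha$, put
\[
m_\alpha=\tilde m_\alpha/e_V(\alpha).
\]
Replacing $\tilde m$ by $a_W\tilde m$ multiplies $\tilde m_\alpha$ by $e_W(\alpha)$, so the germ $(m_\alpha)$ depends only on $m$. For surjective $\alpha$ we recover the Taylor system structure.
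\end{construction}

\begin{prop}
This construction defines a symmetric monoidal functor $h$ from the homotopy category of $\cM$ to $\cA$.
\end{prop}
\begin{proof}
The expansions are natural and multiplicative by construction. Axioms (L1) and (L3) already hold in the Taylor system.

For (L4), let $\tilde m\in\pi_*^H(S^V\otimes X_H)$ represent $m$. The exact functor $N_H^G\colon\Sp_H^\sharp\to\Sp_G^\sharp$ takes $a_V$ to $a_{\Ind V}$. Hence $N_H^G\tilde m\in\pi_*^G(S^{\Ind V}\otimes X_G)$ represents $N_H^Gm$. The base change equivalence $\alpha^*N_H^G\simeq N_{K_H}^K\alpha_H^*$ is natural in $\alpha$, and it takes the family parametrized by $BZ_G$ to the restriction of the family parametrized by $BZ_H$. So $(N_H^G\tilde m)_\alpha=N_{K_H}^K(\tilde m_{\alpha_H})|_{\z_G}$, and (L4) follows from \eqref{eq:euler2}.

For (L2), fix $\alpha$ and $r$, and write $\alpha^*V=V^\alpha\oplus V'$. Let $B\subset BZ_G$ be a product of finite-dimensional projective spaces carrying all homology of degree less than $2r$. Pull $\tilde m$ back over $B$ and apply the Thom isomorphism for $V^\alpha$. This gives a class $y\in\pi_*^K\Gamma(B;S^{V'}\otimes X_K)$, where $\Gamma$ denotes sections and $S^{V'}$ is twisted by the action of $Z_G$. As $B$ is finite, the map
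\[
a_{V'}\colon X_K\otimes H^*(B)\simeq\Gamma(B;X_K)\to\Gamma(B;S^{V'}\otimes X_K)
\]
is an equivalence on $\Phi^K$. Under this equivalence $y$ corresponds to $\tilde m_\alpha|_B$. Hence there is a denominator $W$ for $K$ and a class $y'\in\pi_*^K(S^W\otimes X_K\otimes H^*(B))$ which represents the coefficients of $\tilde m_\alpha|_B$ and satisfies $a_{V'}y'=a_Wy$.

Pull this identity back along a large $\beta\colon J\to K$, in the family parametrized by $BZ_K$, and take $\Phi^J$. The composite of the two families is parametrized by the map $BZ_K\times BZ_G\to BZ_G$ that induces $(w,z)\mapsto\alpha_*w+z$. We obtain
\[
e'(w,z)\,y'_\beta(w,z)\equiv e_W(\beta)(w)\,\tilde m_{\alpha\beta}(\alpha_*w+z)\pmod{z^r}.
\]
Dividing by $e_W(\beta)$ gives (L2).
\end{proof}

We next compute $h$ on cofree objects. Fix $G$ and a denominator $V$. For a Taylor system $M$, let $\Gamma_V(M)$ be the graded space of families of power series $f_\alpha\in M(K)[\![\z_G]\!]$, indexed by the conjugacy classes of \emph{all} large $\alpha\colon K\to G$, such that
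\begin{equation}\label{eq:compatible}
(f_\alpha(z))_\beta(w)=f_{\alpha\beta}(\alpha_*w+z)\quad\text{for every surjection }\beta.
\end{equation}
A family has degree $n$ if $f_\alpha$ has degree $n-2\dim V^\alpha$. It is determined by its values on injective $\alpha$. Multiplication by $e_W(\alpha)$ defines a map $\Gamma_V\to\Gamma_{V\oplus W}$.

\begin{prop}\label{prop:cofree}
Let $Y\in\cB$, let $M=\pi_*Y$, and let $\epsilon\colon h\Phi_*Y\to M$ be the counit.
\begin{enumerate}
\item The map $\tilde x\mapsto(\epsilon\tilde x_\alpha)$ is an isomorphism $\pi_*^G(S^V\otimes(\Phi_*Y)_G)\cong\Gamma_V(M)$. The functor $Y\mapsto(S^V\otimes(\Phi_*Y)_G)^G$ is corepresented by an object of $\cB$ whose homotopy is a projective Taylor system corepresenting $\Gamma_V$.
\item The map $x\mapsto(\epsilon x_\alpha)$ identifies $h\Phi_*Y(G)=\colim_V\Gamma_V(M)$ with the space of germs that satisfy \eqref{eq:compatible} for almost all $\alpha$.
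\item For every $N\in\cA$, composition with $\epsilon$ is a bijection
\[
\Hom_\cA(N,h\Phi_*Y)\cong\Hom_\cT(UN,M).
\]
\end{enumerate}
\end{prop}
\begin{proof}
For a large subgroup $K\subset G$, let $I_K\subset\Map(BK,BG)$ be the space of injections with image conjugate to $K$. Its homotopy orbits under $\Aut(BK)$ are $BW_GK$. By the Thom isomorphism, the $K$th factor in \eqref{eq:comonad} is therefore a shift of $\map_{\Aut(BK)}(C_*I_K,Y(BK))$.

We have $H_*\Aut(BK)=\Sym\z_K\rtimes\Out(K)$. By Lemma~\ref{lem:large}(2), $H_*I_K$ is a sum of copies of $\Sym\z_G$, each of which is free over $\Sym\z_K$. The group $\Out(K)$ permutes these copies transitively. The stabilizer is the image of $N_GK$, which is finite. So $H_*I_K$ is a projective module. It follows that $C_*I_K$ is a retract of a sum of shifted free modules, and that maps out of it are computed on homotopy groups.

The $K$th factor thus consists of the families $(f_\alpha)$, indexed by injections with image conjugate to $K$, that satisfy \eqref{eq:compatible} for isomorphisms $\beta$. Taken over all $K$, these extend uniquely to all large $\alpha$ by image factorization. This proves the isomorphism in (1). The corepresenting object is the sum over $K$ of the left Kan extensions of the shifted modules $C_*I_K$, so it has the stated property.

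For (2), send $(f_\alpha)\in\Gamma_V(M)$ to the germ $(f_\alpha/e_V(\alpha))$. Every germ satisfying \eqref{eq:compatible} arises in this way, by extending by zero on the irregular $\alpha$. If the germ vanishes, then $f_\alpha=0$ for all $W$-regular $\alpha$, for some $W$. Multiplication by $e_W$ then kills the family.

For (3), let $\varphi\colon UN\to M$. By (2), a lift $\tilde\varphi$ must send $n$ to the unique $x$ with $\epsilon x_\alpha=\varphi(n_\alpha)$ for almost all $\alpha$. This $x$ exists by (L2), and $\epsilon x=\varphi(n)$ by (L1). It remains to see that $\tilde\varphi$ is a map of Laurent systems.

Choose $V$ so that (L2) holds for both $n$ and $x$, and so that $\epsilon x_\gamma=\varphi(n_\gamma)$ for all $V$-regular $\gamma$. Let $\alpha$ be $V$-regular, and let $c$ and $c'$ be corresponding coefficients of $e_V(\alpha)n_\alpha$ and $e_V(\alpha)x_\alpha$. As $e'$ is invertible, (L2) expresses $c_\beta$ and $c'_\beta$ by the same formula in terms of $n_{\alpha\beta}$ and $x_{\alpha\beta}$, for almost all $\beta$. Hence $\epsilon c'_\beta=\varphi(c_\beta)$ for almost all $\beta$, which means that $c'=\tilde\varphi(c)$. So $\tilde\varphi$ commutes with expansions. By (L4), the elements $\tilde\varphi(N_H^Gn)$ and $N_H^G\tilde\varphi(n)$ have the same germ, so it also commutes with norms.
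\end{proof}

\section{Weights}\label{sec:weights}

Let $\cG^t\subset\cG$ be the wide subcategory of homomorphisms $\alpha\colon K\to G$ whose image contains $G'$. It contains $\cL$ and $\cN$. For such an $\alpha$, the group $(C_\alpha)_0$ lies in $Z_{G_0}$ and is therefore a torus. The mapping spaces of $\cG^t$ are thus $2$-types. Let $\cG^t_\Q$ be obtained by rationalizing $\pi_2$ of each mapping space while keeping $\pi_0$ and $\pi_1$. This operation preserves finite products, so $\cG^t_\Q$ is again a category.

\begin{prop}\label{prop:psi}
There is an automorphism $\psi$ of $\cG^t_\Q$ which is the identity on objects and on the $1$-truncations of mapping spaces, and which multiplies $\pi_2$ of every mapping space by $2$.
\end{prop}
\begin{proof}
Let $G_t\subset G_0$ be the preimage of the torsion subgroup of the torus $G_0/G'$. Then $U_G=G_0/G_t$ is a $\Q$-vector space. So the extension $G/G_t$ of the finite group $\pi_0G$ by $U_G$ splits. For each $G$, choose a splitting and let $\check G\subset G$ be its preimage, a subgroup that need not be closed. The set $G/\check G$ is a $U_G$-torsor on which $G$ acts by affine maps.

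Let $\check\cG$ be the $(2,1)$-category whose morphisms are the homomorphisms $\alpha$ in $\cG^t$ with $\alpha(\check K)\subset\check G$, and whose $2$-cells are conjugations by elements of the discrete group $\check G$. It maps to $\cG^t$. We claim that
\begin{equation}\label{eq:approx}
\Map_{\check\cG}(BK,BG)\to\tau_{\leq1}\Map_{\cG^t}(BK,BG)
\end{equation}
has connected and rationally acyclic fibres.

Every $\alpha$ carries $K_t$ into $G_t$, so $\check K$ acts on $G/\check G$ through a finite group. Its fixed set is therefore a torsor under $U_G^{\pi_0K}$. The torus $(C_\alpha)_0$ is the identity component of $(Z_{G_0})^{\pi_0K}$. It surjects onto $U_G^{\pi_0K}$, by averaging, and the kernel is its torsion subgroup. Hence it acts transitively on the fixed set, with that torsion subgroup as stabilizer. A coset $g\check G$ is fixed exactly when $g^{-1}\alpha g$ lies in $\check\cG$. So the conjugates of $\alpha$ that lie in $\check\cG$ form a single $\check G$-conjugacy class. For one of them, $C_\alpha\cap\check G$ is an extension of $\pi_0C_\alpha$ by a torsion abelian group. This proves the claim.

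Now consider the category of maps of spaces $\check B\to E$ in which $E$ is a $2$-type with rational $\pi_2$, and $\check B\to B=\tau_{\leq1}E$ has connected, rationally acyclic fibres. The spaces $\check B$ and $B$ have the same cohomology with rational local coefficients pulled back from $B$. So the given section of $E\to B$ over $\check B$ descends uniquely to $B$, and likewise for morphisms. Pointed spaces $K(\pi,2)$ form a category equivalent to that of abelian groups. Our category is therefore equivalent to the category of such maps $\check B\to B$ together with a rational local system $\pi_2E$ on $B$.

Multiplication by $2$ on the local system is a natural automorphism of the identity functor of this category. By \eqref{eq:approx}, the functor $\check\cG\to\cG^t_\Q$ is a category enriched in it, with respect to the cartesian product. Applying the natural automorphism to the mapping objects gives $\psi$.
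\end{proof}

To let $\psi$ act on $\cM$, we need to describe $\cM$ without mentioning representations.

\begin{prop}\label{prop:action}
The automorphism $\psi$ induces compatible symmetric monoidal actions of $\Z$ on $\cM$, $\cB$, $\Sp_G^\sharp$ and $\cB_G^\sharp$. The action on $\cB$ is precomposition with an automorphism that fixes objects and acts on $H_{2j}$ of the mapping spaces of $\cJ_0$ by $2^j$.
\end{prop}
\begin{proof}
The categories $\cO_G^\sharp$ form a subfunctor of $\bO_\bullet$ on $\cJ^\op$. Put $\cD_G=\Fun((\cO_G^\sharp)^\op,\D)$. The transformation $\cS_\bullet\Rightarrow\Sp_\bullet^\sharp$ inverts the maps that are equivalences on large orbits. It therefore induces a transformation $\cD_\bullet\Rightarrow\Sp_\bullet^\sharp$ on $\cJ$. This exhibits $\Sp_G^\sharp$ as the result of inverting representation spheres in $\cD_G$. Indeed, both categories are obtained from $G$-spaces by stabilizing, rationalizing, killing the orbits that are not large, and inverting spheres.

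Let $\Sigma_G$ be the set of compact objects of $\cD_G$ all of whose values are invertible in $\D$. It contains the representation spheres. The image in $\Sp_G^\sharp$ of any element of $\Sigma_G$ is dualizable and has invertible geometric fixed points, so it is invertible. Hence
\[
\Sp_G^\sharp\simeq\cD_G[\Sigma_G^{-1}].
\]

The diagram $\cD_\bullet$ is built from $\cG^t$, its factorization system, the classes $\cL$ and $\cN$, and pullbacks along $\bN$. The same structure exists on $\cG^t_\Q$, and it is preserved by $\cG^t\to\cG^t_\Q$ and by $\psi$. To see this, note that the classes are specified in the homotopy category. Moreover, precomposition with a surjection is an inclusion of components of mapping spaces, and postcomposition with a map in $\cN$ is a covering. Rationalizing $\pi_2$ affects neither these properties nor the fibres of these maps. We obtain categories $\cJ_\Q$, $\cJ_{0,\Q}$ and $\cO^\sharp_{G,\Q}$, on which $\psi$ acts.

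The functors $\cJ_0\to\cJ_{0,\Q}$ and $\cO_G^\sharp\to\cO^\sharp_{G,\Q}$ are bijective on isomorphism classes. We claim that they are homology isomorphisms on mapping spaces. For $\cJ_0$ this is clear. A mapping space in $\cO_G^\sharp$ is a disjoint union of fibres of maps $BC_1\to BC_2$, where the groups $C_1\subset C_2$ have tori as identity components. Passing to identity components replaces each component of the fibre by a finite cover, in the same way before and after rationalization. This reduces the claim to tori, where it is clear.

The categories $\cD_G$, $\cB_G^\sharp$ and $\cB$ are therefore unchanged if we build them from $\cG^t_\Q$. Every morphism of $\cJ_\Q$ lifts to $\cJ$ up to homotopy. So inverting the sets $\Sigma_G$ extends $\Sp_\bullet^\sharp$ to a diagram on $\cJ_\Q$. The automorphism $\psi$ preserves each $\Sigma_G$, and hence acts on this diagram and on its partially lax limit $\cM'$. The proof of Theorem~\ref{thm:linear} shows that $\cM'$ is comonadic over $\cB$, with the same pointwise right adjoint as $\cM$. Thus the restriction $\cM'\to\cM$ is an equivalence. The last assertion follows from the description of $H_*\cJ_0$ in Lemma~\ref{lem:abelian}.
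\end{proof}

An object of the homotopy fixed points $\cB^{h\Z}$ is an object $Y\in\cB$ with an equivalence $\theta\colon Y\to Y\circ\psi$. In particular $\theta$ is an automorphism of each $Y(BG)$, and it satisfies $\theta(s\cdot y)=\psi(s)\cdot\theta(y)$ for $s\in H_*\cJ_0$.

\begin{mydef}
We call $Y\in\cB^{h\Z}$ \emph{pure} if its homotopy is concentrated in even degrees and $\theta$ acts on $\pi_{2w}$ by $2^w$. We call $X\in\cM^{h\Z}$ pure if $\Phi X$ is. Pure objects span full subcategories $\cB^\pure$ and $\cM^\pure$, which are closed under tensor products.
\end{mydef}

\begin{lemma}\label{lem:purebase}
Homotopy groups define an equivalence $\cB^\pure\simeq\cT^\ev$. Similarly, the pure objects of $\D^{h\Z}$ form the ordinary category of even graded vector spaces.
\end{lemma}
\begin{proof}
Let $P=\Sigma^{2w}C_*\Map_{\cJ_0}(BG,-)$, with $\theta=2^w\psi$. This object is pure. If $Y$ is pure, then the mapping spectrum from $P$ to $Y$ in $\cB^{h\Z}$ is the fibre of $2^{-w}\theta-1$ on $\Sigma^{-2w}Y(BG)$. This map is invertible on $\pi_n$ for $n\neq0$ and is zero on $\pi_0$. The mapping \emph{space} is therefore the discrete set $\pi_{2w}Y(BG)$.

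Consequently, any simplicial resolution of $M\in\cT^\ev$ by free objects lifts to a simplicial diagram $P_\bullet$ of sums of objects $P$. Its geometric realization is pure and has homotopy $M$. If $M=\pi_*Y$ with $Y$ pure, then the augmentation lifts too, and $|P_\bullet|\simeq Y$. Thus for pure $Y'$ we have
\[
\Map(Y,Y')\simeq\lim\Hom(\pi_*P_\bullet,\pi_*Y')=\Hom_\cT(\pi_*Y,\pi_*Y').
\]
The proof for $\D$ is the same.
\end{proof}

Every Taylor system is the sum of an even system and a shifted even system. So Lemma~\ref{lem:purebase} shows that every Taylor system has the form $\pi_*Y$. By Proposition~\ref{prop:cofree}, the functor $U\colon\cA\to\cT$ therefore has a right adjoint $L$, with
\begin{equation}\label{eq:L}
L(\pi_*Y)\cong h\Phi_*Y,\qquad(LM)(G)=\colim_V\Gamma_V(M).
\end{equation}
This right adjoint is exact, because each $\Gamma_V$ is.

\begin{prop}\label{prop:pure}
The functor $h\colon\cM^\pure\to\cA^\ev$ is a symmetric monoidal equivalence.
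\end{prop}
\begin{proof}
We first show that $\Phi_*Y$ is pure whenever $Y$ is. Fix $G$ and a denominator $V$, and put $d_K=\dim V^K$. The Thom isomorphism identifies $\Phi S^V\in\cB_G^\sharp$ with the object $K\mapsto\Sigma^{2d_K}\Q$. Make this a homotopy fixed point by letting $\theta$ act by $2^{d_K}$ at $K$. The map $\Phi a_V$ is the family of Euler classes in the groups $H^{2d_K}(BW_GK)$, on which $\psi$ acts by $2^{-d_K}$. So $\Phi a_V$ commutes with $\theta$ up to homotopy, and hence so does
\[
a_V\colon\Phi_*(Y_G)\to\Phi_*(\Phi S^V\otimes Y_G)\simeq S^V\otimes\Phi_*(Y_G).
\]
This map is an equivalence on $\Phi^G$. It follows that $\Gamma_V(\pi_*Y)\to\pi_*\Phi^G\Phi_*Y$ commutes with $\theta$.

The source of this map is a product of shifts of groups $\Hom_{H_*\Aut(BK)}(H_*I_K,\pi_*Y(BK))$. It is even, and $\theta$ acts on its degree $2w$ part by $2^w$, since the same is true of $H_*I_K$, of $\pi_*Y(BK)$, and of $\Phi S^V$. As $V$ varies, the images exhaust $\pi_*\Phi^G\Phi_*Y$. So $\Phi_*Y$ is pure.

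By Lemma~\ref{lem:laxlim}, $\cM^{h\Z}$ is comonadic over $\cB^{h\Z}$. We have just shown that the comonad preserves $\cB^\pure$. So $\cM^\pure$ is comonadic over $\cB^\pure\simeq\cT^\ev$, and in particular it is an ordinary category. The functor $U\colon\cA^\ev\to\cT^\ev$ is exact and conservative and has a right adjoint, so it too is comonadic. By \eqref{eq:L}, the functor $h$ commutes with the right adjoints, and it is therefore an equivalence.
\end{proof}

\section{Rational ultracommutative rings}\label{sec:main}

Let $\mathrm{dg}\cA$ be the category of Laurent systems equipped with a differential of degree $-1$. Let $\mathrm D(\cA)$ be its localization at the quasi-isomorphisms, and define $\mathrm D(\cT)$ in the same way. The proof of \cite[Pr.1.3.5.3]{HA} gives $\mathrm{dg}\cA$ a combinatorial model structure whose cofibrations are the monomorphisms. It is a symmetric monoidal model structure, as tensor products are exact. The exact functors $U$ and $L$ induce an adjunction between $\mathrm D(\cA)$ and $\mathrm D(\cT)$.

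\begin{lemma}\label{lem:r}
There are colimit-preserving symmetric monoidal functors $r\colon\mathrm D(\cA)\to\cM$ and $r\colon\mathrm D(\cT)\to\cB$ with the following properties.
\begin{enumerate}
\item $\Phi r\simeq rU$ and $\Phi^GrX\simeq X(G)$.
\item $hrX\cong H_*X$ as Laurent systems.
\item The second functor is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Proposition~\ref{prop:pure} gives a symmetric monoidal functor $r_0\colon\cA^\ev\simeq\cM^\pure\to\cM$. By the last statement of Lemma~\ref{lem:purebase}, $\Phi^Gr_0M$ is naturally equivalent to $M(G)$ with zero differential.

Let $\mathrm D^\ev$ be the derived category of chain complexes in $\cA^\ev$. Choose a small generating subcategory $\cA_0\subset\cA^\ev$ closed under finite sums and finite tensor products. By the derived Gabriel--Popescu theorem \cite[Th.5.1]{AJS}, $\mathrm D^\ev$ is a localization of $\Fun^\times(\cA_0^\op,\Sp)$, and this localization is symmetric monoidal. The restriction $r_0|_{\cA_0}$ extends uniquely to a colimit-preserving symmetric monoidal functor on $\Fun^\times(\cA_0^\op,\Sp)$. By uniqueness, its composite with $\Phi^G$ is given by passing to $\mathrm D^\ev$, evaluating at $G$, and totalizing. The functors $\Phi^G$ are jointly conservative, so the extension descends to a functor $r_1\colon\mathrm D^\ev\to\cM$. For the same reason, the canonical map $r_1M\to r_0M$ is an equivalence for every $M\in\cA^\ev$.

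Totalization $\mathrm D^\ev\to\mathrm D(\cA)$ is symmetric monoidal. Its right adjoint is conservative, preserves colimits, and satisfies the projection formula. By \cite[Pr.5.29]{MNN}, $\mathrm D(\cA)$ is thus the category of modules in $\mathrm D^\ev$ over $\Lambda=\Q[b^{\pm1}]$, where $b$ has internal degree $2$ and chain degree $-2$. Now $r_1\Lambda$ is the Laurent polynomial algebra on a class $b$ of degree $0$. We define $rX=r_1X\otimes_{\Q[b^{\pm1}]}\Q$, where $b\mapsto1$. Then $\Phi^GrX\simeq X(G)$, and $r$ extends $r_0$.

The resulting isomorphisms $hrX(G)\cong H_*X(G)$ respect expansions and norms when $X$ has zero differential. They do so in general because the inclusion of the cycles of $X$ is surjective on homology.

The same construction applies to $\cT$, and $\Phi r\simeq rU$ by uniqueness of the extensions. Both $\mathrm D(\cT)$ and $\cB$ are generated by the compact objects corepresenting evaluation at the groups $G$. The functor $r$ matches these objects and commutes with evaluation, so it is an equivalence.
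\end{proof}

\begin{theorem}\label{thm:stable}
The functor $r\colon\mathrm D(\cA)\to\cM$ is an equivalence.
\end{theorem}
\begin{proof}
For $M\in\mathrm D(\cT)$, the canonical map $rLM\to\Phi_*rM$ induces on $h$ a map between two cofree Laurent systems on $H_*M$, compatible with the counits. It is therefore an equivalence. It follows that $r$ is fully faithful on maps into objects of the form $LM$, and that every $\Phi_*Y$ lies in its image.

In either category, call a tower $\cdots\to X_1\to X_0=0$ \emph{good} if each fibre of $X_{k+1}\to X_k$ is cofree on an object that vanishes on all groups of dimension less than $k$. We claim that
\begin{equation}\label{eq:converge}
\text{for a good tower, }\lim_jX_j\to X_k\text{ is an equivalence at }G\text{ whenever }k>\dim G.
\end{equation}
In $\cM$ this is clear: limits are computed in each $\Sp_G^\sharp$, where the tower is constant for $k>\dim G$.

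To prove \eqref{eq:converge} in $\mathrm D(\cA)$, fix $G$ and a cofinal sequence of denominators $V$. Let $T_V\in\cM$ corepresent $X\mapsto(S^V\otimes X_G)^G$, and put $P_V=hT_V$. By Proposition~\ref{prop:cofree}(1), $UP_V$ is projective and corepresents $\Gamma_V$. The universal classes define a natural map
\[
\colim_V\Hom_\cA(P_V,N)_*\to N(G),\qquad N\in\cA.
\]
It is surjective, because $N\cong hX$ for some $X$ and every class in $\pi_*\Phi^GX$ comes from a map out of some shift of a $T_V$. It is bijective for $N=LM$ by \eqref{eq:L}. It is then injective for all $N$, since $N$ embeds in $LUN$. Applying this to fibrant objects of $\mathrm{dg}\cA$ gives
\[
X(G)\simeq\colim_V\map(P_V,X),\qquad X\in\mathrm D(\cA).
\]
Now $\map(P_V,LM)\simeq\Gamma_V(M)$ vanishes when $M$ is acyclic on all subgroups of $G$. So for a good tower, $\map(P_V,X_k)$ is constant for $k>\dim G$, for all $V$ simultaneously. This proves \eqref{eq:converge}. In particular $r$ preserves limits of good towers.

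In either category, let $F$ be the fibre of the unit of the cofree adjunction. The functor $r$ commutes with $F$. By Proposition~\ref{prop:comonadic}, $F^kX$ vanishes on groups of dimension less than $k$. So the cofibres $X_k$ of $F^kX\to X$ form a good tower, and its limit is $X$ by \eqref{eq:converge}. Each $X_k$ is a finite extension of cofree objects, so $r$ is fully faithful on maps into $X_k$. Passing to the limit, $r$ is fully faithful.

Finally, if $X\in\cM$, then each $X_k$ lies in the image of $r$. The tower therefore lifts to a good tower in $\mathrm D(\cA)$, and $r$ takes its limit to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorems~\ref{thm:linear} and~\ref{thm:stable},
\[
\UCom_\Q\simeq\CAlg(\cM)\simeq\CAlg(\mathrm D(\cA)).
\]
In $\mathrm{dg}\cA$ every object is cofibrant and flat. The $n$-fold pushout product of a monomorphism is a $\Sigma_n$-equivariant monomorphism. By averaging it is a retract of an induced one, and so it is a projective cofibration. The model category $\mathrm{dg}\cA$ is thus freely powered. By \cite[Th.4.5.4.7]{HA}, $\CAlg(\mathrm D(\cA))$ is the localization of the ordinary category of commutative algebras in $\mathrm{dg}\cA$ at the quasi-isomorphisms. The remaining assertions follow from Lemma~\ref{lem:r}.
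\end{proof}

\section{Rational elliptic cohomology}\label{sec:elliptic}

By Theorem~\ref{thm:A}, every commutative algebra in $\cA$ is realized by an ultracommutative ring. We end by applying this to elliptic curves. The example combines the functions on an elliptic curve used by Greenlees for the circle \cite{Gr05} with the proposal, announced in \cite{BDL} for finite groups, that geometric norms should come from isogenies.

Let $E$ be the universal curve over the moduli stack of elliptic curves over $\Q$, and let $\omega=\mathrm{Lie}(E)^\vee$. For an abelian group $G$ with character group $\widehat G$, let $\mathfrak U_G$ be the stack classifying an elliptic curve together with a homomorphism $\phi\colon\widehat G\to E$ such that $\phi(\chi)$ is nowhere zero for every $\chi\neq1$.

\begin{theorem}
There is a rational ultracommutative ring $R$ with the following properties.
\begin{enumerate}
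\item If $G$ is not abelian, then $\Phi^GR=0$.
\item If $G$ is abelian, then $\pi_*\Phi^GR$ is even and $\pi_{2k}\Phi^GR=\Gamma(\mathfrak U_G,\omega^k)$.
\item If $G$ is abelian, $H\subset G$ has finite index, and $F=\ker(\widehat G\to\widehat H)$, then the geometric norm is pullback along the map $\mathfrak U_G\to\mathfrak U_H$ given by $(E,\phi)\mapsto(E/\phi(F),\bar\phi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Define $A(G)$ and its norms by (1)--(3). In (3) we identify the two line bundles $\omega$ by means of the isogeny, which is \'etale. Axiom (L3) is clear. It remains to define expansions and to check the other axioms.

Let $\alpha\colon K\to G$ be a large homomorphism of abelian groups. Given $\phi\in\mathfrak U_K$ and $v\in\mathrm{Lie}(E)$, put
\[
\phi_z(\chi)=\phi(\chi\circ\alpha)+\exp(\langle\chi,z\rangle v),\qquad a_\alpha(z)=a(\phi_z).
\]
If $a$ is a section of $\omega^k$, then the terms of degree $j$ in $z$ are homogeneous of degree $j$ in $v$, and so define sections of $\omega^{k+j}$. Thus $a_\alpha$ has the correct degree.

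The poles of $a$ are bounded by a finite sum of divisors $\{\phi(\chi_i)=0\}$, with each $\chi_i$ of infinite order. A local equation for such a divisor pulls back to a unit if $\chi_i\circ\alpha\neq1$, and to a unit multiple of $\langle\chi_i,z\rangle$ otherwise. So for $V=\bigoplus_i\chi_i$, the series $e_V(\alpha)a_\alpha$ is a power series.

Axioms (L1) and (L2) hold because $\exp$ is a homomorphism. For (L4), note that $F$ is finite, so $\phi_z$ is independent of $z$ on $F$. Moreover $\alpha$ identifies $F$ with $\ker(\widehat K\to\widehat{K_H})$, and isogenies commute with $\exp$. This gives (L4).

Now let $G$ be non-abelian. Choose an irreducible representation $W$ of dimension greater than one, and let $V=\mathrm{End}(W)/\mathbf C$. Every abelian subgroup of $G$ fixes a nonzero vector of $V$. If $K$ is abelian, then so is $\alpha(K)Z_G$, and hence $\alpha$ is not $V$-regular. So $A(K)=0$ for almost all $\alpha\colon K\to G$. The ring of germs on $G$ is therefore zero, and all axioms involving a non-abelian group hold trivially.

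We have shown that $A$ is a commutative algebra in $\cA$. Giving it the zero differential and applying Theorem~\ref{thm:A} produces $R$.
\end{proof}

\end{document}
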